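\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Subquotients of $L^p$ spaces]{On subquotients of noncommutative $L^p$ spaces and tensor extensions of completely bounded maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a $\text{II}_1$ factor with separable predual, let $\N$ be any von Neumann algebra, and let $1<p,q<\infty$, $q\ne2$. We show that if $L^q(\M)$ is isomorphic as a Banach space to a quotient of a subspace of $L^p(\N)$, then $\M$ or its opposite sits in $\N\vt B(\ell^2)$ as the range of a normal conditional expectation. From this we obtain the converse of Junge's tensor extension theorem. For $p\ne2$, an arbitrary von Neumann algebra is QWEP if and only if every completely bounded map on $\ell^p$ remains bounded after tensoring with its $L^p$ space. In particular, completely bounded maps need not have such extensions. It also follows that the completely bounded norm of a matrix on $\ell^p$ cannot be computed to within any constant factor. The proof linearizes a nearest point map along a random walk on the unitary group.
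\end{abstract}

\maketitle

\section{Introduction}

How much of a von Neumann algebra can be seen in its $L^p$ space? For isometric maps a model answer was laid out by Sherman [S], following Yeadon and Watanabe. He calls an isometry $T$ between noncommutative $L^p$ spaces \textbf{typical} if
\begin{equation}\label{E:typical}
T(\varphi^{1/p})=w(\varphi\circ J^{-1}\circ P)^{1/p}
\end{equation}
for all positive normal functionals $\varphi$. Here $J$ is a normal Jordan *-monomorphism, $P$ is a normal positive projection onto its range, and $w$ is a partial isometry with $w^*w=J(1)$. We will recover such a pair $J,P$ from a much weaker relation between the $L^p$ spaces, one which supplies no linear map in either direction.

A \textbf{subquotient} of a Banach space $E$ is a space $Y/Z$, where $Z\subset Y\subset E$ are closed subspaces. Subquotients inherit the boundedness of vector-valued extensions of operators, and by a theorem of Hernandez (Theorem \ref{T:hernandez} below) they essentially account for all such inheritance. This ties them to a basic problem about complete boundedness. A map $T$ on $\ell^p$, or on the Schatten class $S^p$, is completely bounded exactly when $T\otimes\id_{S^p}$ is bounded [P3]. One would like to replace the coefficient space $S^p$ by any $L^p(\M)$. This is harmless for $p=1,2$, and Junge [J] proved that it is allowed for all $p$ when $\M$ is QWEP, that is, a quotient of a C*-algebra with the weak expectation property. As far as we know, the following has remained open.

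\begin{question}\label{Q:tensor}
Let $1<p<\infty$, $p\ne2$. Is $T\otimes\id_{L^p(\M)}$ bounded for every completely bounded $T$ and every von Neumann algebra $\M$? If not, for which $\M$ is this true?
\end{question}

Our main result is a structure theorem for subquotients.

\begin{theorem}\label{T:main}
Let $\M$ be a $\text{II}_1$ factor with separable predual, $\N$ a von Neumann algebra, and $1<p,q<\infty$, $q\ne2$. Suppose that $L^q(\M)$ is isomorphic to a subquotient of $L^p(\N)$. Then there are a normal *-isomorphism or *-antiisomorphism $J$ of $\M$ into $\N\vt B(\ell^2)$, not necessarily unital, and a normal conditional expectation $P$ from $\N\vt B(\ell^2)$ onto $J(\M)$.

Consequently, for $p\ne2$, the space $L^p(\M)$ is isomorphic to a subquotient of $L^p(\N\vt B(\ell^2))$ if and only if there is a typical isometry of the first space into the second.
\end{theorem}

No bound on the distortion is needed, and no operator space structure is involved. The theorem leads to a complete answer to Question \ref{Q:tensor}.

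\begin{theorem}\label{T:qwep}
Let $1<p<\infty$, $p\ne2$. For any von Neumann algebra $\M$ the following are equivalent:
\begin{enumerate}
\item $\M$ is QWEP;
\item for every completely bounded $T$ on $S^p$, the map $T\otimes\id$ has norm at most $\|T\|_{cb}$ on $L^p(B(\ell^2)\vt\M)$;
\item for every completely bounded $T$ on $\ell^p$, the map $T\otimes\id$ is bounded on $\ell^p(L^p(\M))$;
\item $L^p(\M)$ is isomorphic to a subquotient of $L^p(\N)$ for some QWEP algebra $\N$.
\end{enumerate}
\end{theorem}

The implication (1) $\Rightarrow$ (2) is Junge's; our contribution is (3) $\Rightarrow$ (1). A $\text{II}_1$ factor with separable predual is QWEP if and only if it embeds in an ultrapower of the hyperfinite factor $\mathcal R$ [Ki], and there are factors which do not [JNVWY]. Combining Theorem \ref{T:qwep} with this fact and its effective form [GH] gives

\begin{corollary}\label{T:cor}
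Let $1<p<\infty$, $p\ne2$.
\begin{enumerate}
\item There are a $\text{II}_1$ factor $\M$ and a completely bounded map on $\ell^p$ whose extension to $\ell^p(L^p(\M))$ is unbounded.
\item If $p$ is rational and $C\ge1$, no algorithm takes each square matrix $T$ over $\mathbb Q[i]$ to a rational number between $\|T\|_{cb}$ and $C\|T\|_{cb}$, where $T$ acts on $\ell^p_n$.
\end{enumerate}
\end{corollary}

Here is the plan. By duality we may take $p,q>2$. Given a quotient map onto $L^q(\M)$, we lift the whole orbit $a\mapsto ax$ of an element $x$ under a group of unitaries, and we choose the lifting of least column norm. This choice is nonlinear. In Section \ref{S:lift} we show that it becomes linear, and compatible with left multiplication, far out along a random walk. (Automatic additivity is also the theme of the extension property in [S], although our mechanism is different.) Two cases remain. If the liftings of distant unitaries stay correlated, Section \ref{S:exp} builds $J$ and $P$ from them. If they do not, Section \ref{S:mixing} shows that the $L^q$ norm would be comparable to the $L^2$ norm on certain elements with small support, which is absurd. The applications are in Section \ref{S:tensor}.

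\section{History and background}

Subquotients are much more plentiful than subspaces. For $2<q<p$, the space $L^q[0,1]$ is a quotient of $L^p[0,1]$ but not a subspace, and Xu [X] showed that the column space $C_q$ is a subquotient of $C_p\oplus R_p$ as an operator space. In the other direction, Pisier [P1] proved that $S^q$, $q\ne2$, is not a subquotient of a reflexive commutative $L^p$ space. For isomorphisms, the hyperfinite semifinite $L^p$ spaces were classified by Haagerup, Rosenthal and Sukochev [HRS]. Huang and Sukochev [HS] recently separated type III from semifinite algebras, and Gao, Huang and Zhu [GHZ] classified the hyperfinite type III spaces. The last paper averages a linear embedding over compact unitary groups until the results of [S] apply. We have neither a linear embedding nor an invariant mean.

Several ideas below are borrowed. Averaging the square function of an operator goes back to Johnson, Maurey, Schechtman and Tzafriri [JMST]. Random walks on the unitary group of a $\text{II}_1$ factor were studied by Das and Peterson [DP], and our interplay between left and right harmonicity is modeled on Kaimanovich's double ergodicity [Ka]. The last step of Section \ref{S:exp} is the averaging argument of Popa's intertwining technique [Po].

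\bigskip

We use Haagerup's $L^p$ spaces; see [PX] and [HJX]. They consist of measurable operators affiliated with the continuous core $\widetilde\N$. We write $\Tr$ for the canonical trace of $\widetilde\N$ and $\tr$ for the usual functional on $L^1(\N)$. For $\xi\in L^p(\N)$ and $t>0$,
\begin{equation}\label{E:dist}
\Tr\big(1_{(t,\infty)}(|\xi|)\big)=t^{-p}\|\xi\|_p^p .
\end{equation}
Now let $p>2$ and $r=p/2$. By \eqref{E:dist}, if $e\in\widetilde\N$ is a projection of finite trace, then $\xi\mapsto\xi e$ is bounded from $L^p(\N)$ to $L^2(\widetilde\N,\Tr)$, and $\xi\mapsto e\xi e$ is bounded from $L^r(\N)$ to $L^1(\widetilde\N,\Tr)$. We also need these standard facts.

\begin{enumerate}
\item[(F1)] Clarkson's inequality: $\|\frac{\xi+\eta}2\|_p^p+\|\frac{\xi-\eta}2\|_p^p\le\frac12(\|\xi\|_p^p+\|\eta\|_p^p)$.
\item[(F2)] The derivative of $\|\cdot\|_r^r$ at $k\in L^r(\N)_+$ is $r\operatorname{Re}\tr(k^{r-1}\,\cdot)$. The maps $k\mapsto k^{r-1}$ and $k\mapsto k^{1/2}$ are uniformly continuous on bounded subsets of $L^r(\N)_+$ ([R], Lemma 3.2).
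\item[(F3)] $L^r(\N)$ is uniformly smooth of power type $s=\min(r,2)$. So for each $k$ there is a bounded real-linear functional $\ell_k$ with $\|k+l\|_r^s\le\|k\|_r^s+\ell_k(l)+C_r\|l\|_r^s$ for all $l$.
\item[(F4)] Lust-Piquard's Khintchine inequality: for independent random signs $\varepsilon_i$,
$$\E\Big\|\sum\varepsilon_iy_i\Big\|_p^2\le K_p\max\Big(\Big\|\sum y_i^*y_i\Big\|_r,\Big\|\sum y_iy_i^*\Big\|_r\Big).$$
\item[(F5)] If $\left(\begin{smallmatrix}k_1&\xi\\ \xi^*&k_2\end{smallmatrix}\right)\ge0$, then $\xi=k_1^{1/2}zk_2^{1/2}$ for a contraction $z\in\N$.
\item[(F6)] If $0\le l\le k$ in $L^r(\N)$, then $\|l\|_r^r\le\tr(k^{r-1}l)$.
\end{enumerate}
To see (F6), write $l=k^{1/2}zk^{1/2}$ with $0\le z\le1$. Kosaki's interpolation theorem [Ko] gives $\|l\|_r\le\|z\|^{1-1/r}\|k^{r/2}zk^{r/2}\|_1^{1/r}$.

A \textit{column} is an element of $L^p(\N\vt B(\ell^2))(1\otimes e_{11})$. We identify $\N$ with the $(1,1)$ corner, so that $\xi^*\eta\in L^r(\N)$ for columns $\xi,\eta$. The next lemma belongs to the theory of $L^p$ modules [JS].

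\begin{lemma}\label{T:dilation}${}$
\begin{enumerate}
\item A bounded positive definite kernel $\Phi$ on a countable set, with values in $L^r(\N)$, has the form $\Phi(x,y)=\zeta_x^*\zeta_y$ for columns $\zeta_x$.
\item If $\M_*$ is separable and $\Psi:\M\to L^r(\N)$ is normal and completely positive, then $\Psi(x)=\Xi^*\pi(x)\Xi$ for a column $\Xi$ and a normal *-homomorphism $\pi:\M\to\N\vt B(\ell^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), rescale the columns of the square root of $[2^{-i-j}\Phi(x_i,x_j)]_{i,j}$. For (2), write $\Psi(x)=\Psi(1)^{1/2}v(x)\Psi(1)^{1/2}$ with $v:\M\to\N$ normal and completely positive, and take Paschke's dilation of $v$ [Pa]. The dilation module is countably generated, so it is a summand of the module of columns over $\N$.
\end{proof}

Finally we quote two theorems.

\begin{theorem}\label{T:goldstein} (Goldstein [Go]; see also [HL])
Let $V$ be a bounded bilinear form on a C*-algebra such that $V(x,y)=0$ whenever $x,y$ are self-adjoint and $xy=0$. Then $V(x,y)=\varphi(xy)+\psi(yx)$ for some bounded functionals $\varphi,\psi$.
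\end{theorem}

\begin{theorem}\label{T:hernandez} (Hernandez [He]; see also [P2])
Let $1<p<\infty$ and let $X,E$ be Banach spaces. Suppose that for every $n$ and every scalar $n\times n$ matrix $T$, the norm of $T\otimes\id$ on $\ell^p_n(X)$ is at most $C$ times its norm on $\ell^p_n(E)$. Then $X$ is $C$-isomorphic to a subquotient of an ultraproduct of Bochner spaces $L^p(\nu_i;E)$.
\end{theorem}

\section{Harmonic forms}

Through Section \ref{S:mixing}, $\M$ is a $\text{II}_1$ factor with separable predual and tracial state $\tau$. Fix a countable subgroup $G$ of its unitary group which is dense for $\|\cdot\|_2$ and contains symmetries $2e-1$ with $\tau(e)>0$ arbitrarily small. Fix a probability measure $\mu$ on $G$ with full support. Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_0=1$, $w_n=g_n\cdots g_1$. With a fixed free ultrafilter $\mathcal U$, define a mean on $G$ by
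$$m_b\,f(b)=\lim_{n\to\mathcal U}\frac1n\sum_{k=1}^n\E f(w_k).$$
The subscript indicates the variable. If $f$ is bounded with values in a reflexive space, the limit is taken weakly. It then lies in the closed convex hull of the range of $f$, and Jensen's inequality holds.

The mean need not be invariant, but it is stationary:
\begin{equation}\label{E:stat}
m_b\,f(b)=\sum_g\mu(g)\,m_b\,f(gb).
\end{equation}
For bounded vector-valued functions we write $f(b)\approx f'(b)$ when $m_b\|f(b)-f'(b)\|=0$. By \eqref{E:stat}, this implies $f(gb)\approx f'(gb)$ for each $g\in G$.

\begin{lemma}\label{T:mart}
Let $h$ be a bounded function from $G$ to a reflexive Banach space, with $h(x)=\sum_g\mu(g)h(gx)$. Then $h(w_n)$ converges almost surely, $m_b\,h(b)=h(1)$, and $h(gb)\approx h(b)$ for every $g\in G$.
\end{lemma}

\begin{proof}
The sequence $h(w_n)$ is a bounded martingale with expectation $h(1)$, so it converges almost surely and in mean. Also $\mu(g)\E\|h(gw_n)-h(w_n)\|\le\E\|h(w_{n+1})-h(w_n)\|\to0$.
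\end{proof}

Sesquilinear forms will be linear in the second variable. The following lemma is our substitute for an invariant mean. It is the reason for walking on a dense group of unitaries, and not just a generating one.

\begin{lemma}\label{T:forms}${}$
\begin{enumerate}
\item If $\psi\in\M_*$ satisfies $\psi=\sum\mu(g)\psi(g\cdot g^*)$, or $\psi=\sum\mu(g)\psi(g^*\cdot g)$, then $\psi$ is a multiple of $\tau$.
\item Let $\beta$ be a bounded separately normal sesquilinear form on $\M$. Suppose that $\beta(u,u)=\beta(1,1)$ for all unitaries $u$, and that $\beta(x,y)=\sum\mu(g)\beta(gx,gy)$. Then $\beta(x,y)=\varphi(x^*y)$ for some $\varphi\in\M_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The averaging operator in question is a contraction on $L^1(\M)$ and $L^2(\M)$. By strict convexity its fixed points in $L^2(\M)$ commute with $G$, so they are scalars. By the mean ergodic theorem and density, its Ces\`aro means converge to $\tau(\cdot)1$ pointwise on $L^1(\M)$.

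(2) Let $e$ be a projection, and let $u,v$ be unitaries of $e\M e$ and $(1-e)\M(1-e)$. Since $\beta(zu+v,zu+v)$ does not depend on $z\in\mathbb T$, we have $\beta(u,v)=0$. By linearity $\beta$ vanishes on $e\M e\times(1-e)\M(1-e)$. So Theorem \ref{T:goldstein} applies to $(x,y)\mapsto\beta(x^*,y)$, and
$$\beta(x,y)=\varphi(x^*y)+\psi(yx^*).$$
As $\beta(x,\cdot)$ is normal, we may replace $\varphi$ and $\psi$ by their normal parts. The last hypothesis, with $x=1$, says that $\psi=\sum\mu(g)\psi(g\cdot g^*)$. By (1), $\psi$ is a trace and can be absorbed into $\varphi$.
\end{proof}

\section{Minimal liftings}\label{S:lift}

We will prove something stronger than Theorem \ref{T:main}: it is enough to be able to lift the bounded elements.

\begin{theorem}\label{T:tech}
Let $2<p,q<\infty$, let $Y\subset L^p(\N)$ be a closed subspace, and let $Q:Y\to L^q(\M)$ be a bounded linear map whose range contains $\M$. Then there are $J$ and $P$ as in Theorem \ref{T:main}.
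\end{theorem}

These hypotheses remain in force until the end of the proof, and $r=p/2$. Put $\A=\N\oplus\N^{\mathrm{op}}$, and regard $Y$ as a subspace of $L^p(\A)$ by $y\mapsto y\oplus y^{\mathrm{op}}$. This changes the norm by a constant factor and lets us write (F4) with columns only:
\begin{equation}\label{E:khin}
\E\Big\|\sum\varepsilon_iy_i\Big\|_p^2\le K\Big\|\sum y_i^*y_i\Big\|_r,\qquad y_i\in Y.
\end{equation}

Let $W$ be the set of finite words in the alphabet $G$, and let $\bar a\in G$ be the product of the letters of $a\in W$. Define a mean $m_a$ on $W$ by the same formula as before, with the random word $(g_1,\dots,g_k)$ in place of $w_k$. For bounded functions $F,F':W\to L^p(\A)$, set
$$\ip F{F'}=m_a\,F(a)^*F'(a)\in L^r(\A),\qquad\|F\|=\|\ip FF\|_r^{1/2}.$$
Gram matrices are positive, so by Lemma \ref{T:dilation}(1) every finite dimensional space of such functions is isometric to a space of columns. Thus $\|\cdot\|$ is a seminorm satisfying Clarkson's inequality, and $\|\ip F{F'}\|_r\le\|F\|\|F'\|$. The separated completion $\W$ is uniformly convex, hence reflexive.

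A \textbf{lifting} of $x\in\M$ is a bounded function $F:W\to Y$ with $QF(a)=\bar ax$ for all $a$. Let $\Li(x)$ be the closure in $\W$ of the set of liftings of $x$, and put
$$\rho(x)=\inf\{\|F\|:F\in\Li(x)\}.$$

\begin{lemma}\label{T:rho}
Each $\Li(x)$ is a coset of the closed subspace $\Li(0)$, depending linearly on $x$. There is a constant $C_0$ with the following properties.
\begin{enumerate}
\item $\rho(x)\le C_0\|x\|_\infty$, and $\rho(x)\to0$ as $\|x\|_2\to0$ with $\|x\|_\infty$ bounded.
\item If the right support of $x$ has trace at most $t$, then $\|x\|_2\le C_0\,t^{1/2-1/q}\rho(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=Y/\ker Q$, a reflexive space which $Q$ injects into $L^q(\M)$. The resulting inclusion $j:\M\to X$ is bounded by the closed graph theorem. So each $x$ has a lifting with $\|F(a)\|_p=\|j(\bar ax)\|$. This proves the first assertion, and gives $\rho(x)\le\sup_{g\in G}\|j(gx)\|$.

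The map $j$ is weak*-weak continuous on bounded sets, because its weak cluster points are determined by their images in $L^q(\M)$. Hence $j^*$ carries the unit ball of $X^*$ to a weakly compact subset of $\M_*$. By Akemann's criterion ([T], Theorem III.5.4), $\|j(x)\|\to0$ as $\|x\|_2\to0$ in a bounded set. This gives (1).

For (2), let $F$ be a lifting of $x$ and $\epsilon>0$. Some finitely supported probability $\nu$ on $W$ satisfies $\|\sum\nu(a)F(a)^*F(a)\|_r\le\|F\|^2+\epsilon$. Put $x_\varepsilon=\sum\varepsilon_a\nu(a)^{1/2}\bar ax$. By \eqref{E:khin},
$$\E\|x_\varepsilon\|_q^2\le K\|Q\|^2(\|F\|^2+\epsilon).$$
On the other hand $\E\|x_\varepsilon\|_2^2=\|x\|_2^2$, and H\"older's inequality gives $\|x_\varepsilon\|_2\le t^{1/2-1/q}\|x_\varepsilon\|_q$.
\end{proof}

Let $\lambda_x$ be the unique element of least norm in $\Li(x)$. Applying (F1) to $\lambda_x$ and any $F\in\Li(x)$, whose midpoint is again in $\Li(x)$, we get
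\begin{equation}\label{E:near}
\|F-\lambda_x\|^p\le2^{p-1}\big(\|F\|^p-\rho(x)^p\big).
\end{equation}
Taking $F=\lambda_y+\lambda_{x-y}$ here and using Lemma \ref{T:rho}(1), we see that $x\mapsto\lambda_x$ is uniformly $\|\cdot\|_2$-continuous on bounded subsets of $\M$. Differentiating $\|\lambda_x+zF\|^p$ at $z=0$ by (F2), we also get
\begin{equation}\label{E:euler}
\tr\big(\ip{\lambda_x}{\lambda_x}^{r-1}\ip{\lambda_x}F\big)=0,\qquad F\in\Li(0).
\end{equation}

We work with words so that liftings can be glued. For $g\in G$, let $U_gF$ take the value $F(a)$ at the word $ag$, and the value $0$ at words not ending in $g$. Then $\ip{U_gF}{U_{g'}F'}=\delta_{g,g'}\mu(g)\ip F{F'}$. So for bounded families $(F_g),(F'_g)$ in $\W$ the series $\sum U_gF_g$ converges, uniformly over families with a given bound, and
\begin{equation}\label{E:glue}
\Big\langle\sum U_gF_g,\sum U_gF'_g\Big\rangle=\sum\mu(g)\ip{F_g}{F'_g},\qquad
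\Big\|\sum U_gF_g\Big\|^p\le\sum\mu(g)\|F_g\|^p.
\end{equation}
The inequality is the convexity of $\|\cdot\|_r^r$. If $F_g\in\Li(gx)$ for all $g$, then $\sum U_gF_g\in\Li(x)$. This is clear for uniformly bounded liftings. In general, approximate finitely many $F_g$ by liftings and replace the others by uniformly bounded ones.

\begin{lemma}\label{T:harm}
There is a bounded family $\zeta_x\in\Li(x)$, $x\in G$, such that $\zeta_b\approx\lambda_b$ and the kernel $\Phi(x,y)=\ip{\zeta_x}{\zeta_y}$ satisfies
\begin{equation}\label{E:harm}
\Phi(x,y)=\sum_g\mu(g)\Phi(gx,gy).
\end{equation}
\end{lemma}

\begin{proof}
Gluing the elements $\lambda_{gx}$ shows that $\rho(x)^p\le\sum\mu(g)\rho(gx)^p$. So $\E\rho(w_nx)^p$ increases to a limit $R(x)\le C_0^p$, and $\E R(w_k)=R(1)$ for all $k$.

Define $\lambda^0_x=\lambda_x$ and $\lambda^{n+1}_x=\sum U_g\lambda^n_{gx}$. By induction, $\lambda^n_x\in\Li(x)$ and $\|\lambda^n_x\|^p\le\E\rho(w_nx)^p$. Let $\zeta_x$ be the weak limit along $\mathcal U$ of $\frac1n\sum_{k<n}\lambda^k_x$. Then $\zeta_x\in\Li(x)$, $\|\zeta_x\|^p\le R(x)$, and $\zeta_x=\sum U_g\zeta_{gx}$. The last identity and \eqref{E:glue} give \eqref{E:harm}. Finally,
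$$0\le\E\big(\|\zeta_{w_k}\|^p-\rho(w_k)^p\big)\le R(1)-\E\rho(w_k)^p\longrightarrow0,$$
so $\zeta_b\approx\lambda_b$ by \eqref{E:near}.
\end{proof}

From now on write $h(x)=\Phi(x,x)$. Lemma \ref{T:mart} applies to $h$. So for $u\in G$ we have $\lambda_{ub}\approx\zeta_{ub}$ and
\begin{equation}\label{E:flat}
\ip{\lambda_{ub}}{\lambda_{ub}}\approx h(b).
\end{equation}
By uniform continuity of $\lambda$, \eqref{E:flat} holds for every unitary $u\in\M$. Thus the weight in \eqref{E:euler} is asymptotically the same for all the elements $ub$, and \eqref{E:euler} becomes an orthogonality relation for a single Hilbert space structure. This is what forces linearity.

\begin{proposition}\label{T:linear}
If $u_1,\dots,u_n\in\M$ are unitaries and $\sum c_iu_i=0$, then $\sum c_i\lambda_{u_ib}\approx0$.
\end{proposition}

\begin{proof}
Put $F(b)=\sum c_i\lambda_{u_ib}$, which belongs to $\Li(0)$. Put also $k_i(b)=\ip{\lambda_{u_ib}}{\lambda_{u_ib}}$ and $k(b)=\sum k_i(b)$. By \eqref{E:flat} and (F2), $k(b)^{r-1}\approx n^{r-1}k_i(b)^{r-1}$ for each $i$. So \eqref{E:euler} gives $\tr(k(b)^{r-1}\ip{\lambda_{u_ib}}{F(b)})\approx0$. Multiply by $\bar c_i$ and add:
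$$\tr\big(k(b)^{r-1}\ip{F(b)}{F(b)}\big)\approx0.$$
Since $\ip{F(b)}{F(b)}\le(\sum|c_i|^2)k(b)$, (F6) implies $F(b)\approx0$.
\end{proof}

For $x\in\M$, write $x=\sum c_iu_i$ with unitaries $u_i$ and define $\xi_x(b)=\sum c_i\lambda_{u_ib}$. Up to $\approx$, this is well defined and linear in $x$, and $\xi_g(b)\approx\zeta_{gb}$ for $g\in G$. A self-adjoint contraction $x$ is the real part of the unitary $x+i(1-x^2)^{1/2}$, which depends continuously on $x$. So we may take $\|\xi_x(b)\|\le2C_0\|x\|_\infty$, and on bounded sets $x\mapsto\xi_x$ is continuous from $\|\cdot\|_2$ to the seminorm $m_b\|\cdot\|$.

\begin{proposition}\label{T:inv}${}$
\begin{enumerate}
\item For every bounded family $(z_b)_{b\in G}$ in $L^r(\A)^*$ there is $\varphi\in\M_*$ such that $m_b\,z_b(\ip{\xi_x(b)}{\xi_y(b)})=\varphi(x^*y)$ for all $x,y\in\M$.
\item $m_b\,\ip{\xi_x(b)}{\xi_y(b)}=\tau(x^*y)h(1)$.
\end{enumerate}
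\end{proposition}

\begin{proof}
The left side of (1) is a bounded, separately normal form $\beta(x,y)$, and $\beta(u,u)=\beta(1,1)$ by \eqref{E:flat}. For $x,y\in G$ it equals $m_b\,z_b(\Phi(xb,yb))$, so \eqref{E:harm} gives $\beta(x,y)=\sum\mu(g)\beta(gx,gy)$. This identity extends to $\M$ by linearity and normality. Now apply Lemma \ref{T:forms}(2).

If $z_b=z$ does not depend on $b$, then \eqref{E:stat} gives in the same way $\beta(x,y)=\sum\mu(g)\beta(xg,yg)$. By Lemma \ref{T:forms}(1), $\varphi=\varphi(1)\tau$. And $\varphi(1)=m_b\,z(h(b))=z(h(1))$.
\end{proof}

\section{Conditional expectations from correlated liftings}\label{S:exp}

Call $\Phi$ \textbf{mixing} if $\Phi(x,b)\approx0$ for every $x\in G$. In this section we suppose that it is not, and fix $x_0\in G$ with $m_b\|\Phi(x_0,b)\|_r>0$. We first find multipliers $B(b)$ which remove the oscillation of $\Phi(x_0,b)$. Since $\A$ need not be semifinite, we must keep their modular spectrum bounded.

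\begin{lemma}\label{T:mult}
There are a bounded function $B:G\to\A$ and projections $e,e'\in\widetilde\A$ of finite trace such that $B(b)e=e'B(b)e$ for all $b$, and
$$e\big(m_b\,\Phi(x_0,b)B(b)\big)e\ne0.$$
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that $E_0=\{b:\|\Phi(x_0,b)\|_r\ge\delta\}$ has positive mean, and let $C$ bound all the norms $\|h(x)\|_r$.

We begin with a smoothing device. Let $\psi\in L^r(\A)_+$ have norm at most $2C$ and support $s(\psi)$. For $y\in s(\psi)\A s(\psi)$ and $f\in L^1(\mathbb R)$, write $\sigma_t(y)=\psi^{it}y\psi^{-it}$ and $\sigma_f(y)=\int f(t)\sigma_t(y)\,dt$. If $y$ is a contraction, then $z\mapsto\psi^{1/2+z}y\psi^{1/2-z}$ is holomorphic and bounded by $2C$ in $L^r(\A)$ on the strip $|\operatorname{Re}z|<1/2$. By Cauchy's estimate,
$$\|\psi^{1/2}(\sigma_t(y)-y)\psi^{1/2}\|_r\le4C|t|.$$
Fix an even Schwartz probability density $\alpha$ with compactly supported Fourier transform and $4C\int|t|\alpha(t)\,dt\le\delta/4$. Put $f=\alpha*\alpha$ and $f_1(t)=f(t-i/2)$. Then $f_1$ is integrable, its Fourier transform has compact support, and $\psi^{1/2}\sigma_{f_1}(y)=\sigma_f(y)\psi^{1/2}$. These functions do not depend on $\psi$.

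Let $\kappa=(\delta^2/8C)^r$, and choose $\epsilon\in(0,\delta/4)$ with $(2C)^{r-1}\|f_1\|_1\epsilon\le\kappa/2$. By Lemma \ref{T:mart} and (F2), $h(w_n)^{1/2}$ converges almost surely. So outside a set of arbitrarily small mean, $h(b)^{1/2}$ stays close to a finite set. Hence there is $k\in L^r(\A)_+$, $\|k\|_r\le C$, for which
$$E=\{b\in E_0:\|h(b)^{1/2}-k^{1/2}\|_p\le C^{-1/2}\epsilon\}$$
has positive mean. Take $\psi=h(x_0)+k$. By (F5), $\Phi(x_0,b)=h(x_0)^{1/2}z_bh(b)^{1/2}$ with $z_b$ a contraction. As $h(x_0)\le\psi$ and $k\le\psi$, there are contractions $y_b\in s(\psi)\A s(\psi)$ with
\begin{equation}\label{E:approx}
\|\Phi(x_0,b)-\psi^{1/2}y_b\psi^{1/2}\|_r\le\epsilon,\qquad b\in E.
\end{equation}

For $b\in E$, put $y'_b=\sigma_\alpha(y_b)$. Then $\|\psi^{1/2}y'_b\psi^{1/2}\|_r\ge\delta/2$. By H\"older's inequality, $l=\psi^{1/2}y'_by'^*_b\psi^{1/2}$ has norm at least $\delta^2/8C$. Since $l\le\psi$, (F6) gives $\tr(\psi^ry'_by'^*_b)\ge\kappa$.

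Define $B(b)=\sigma_{f_1}(y_b^*)$ for $b\in E$, and $B(b)=0$ otherwise. The functional $\tr(\psi^r\,\cdot)$ is $\sigma$-invariant, so for $b\in E$,
$$\tr\big(\psi^{r-1}\cdot\psi^{1/2}y_b\psi^{1/2}B(b)\big)=\tr\big(\psi^ry_b\,\sigma_f(y_b^*)\big)=\tr(\psi^ry'_by'^*_b)\ge\kappa.$$
With \eqref{E:approx}, this yields $\operatorname{Re}\tr(\psi^{r-1}\Phi(x_0,b)B(b))\ge\kappa/2$ on $E$. Therefore $D=m_b\,\Phi(x_0,b)B(b)$ is nonzero. Note that $D=s(\psi)Ds(\psi)$.

The projections $e_t=1_{(t,\infty)}(\psi)\in\widetilde\A$ have finite trace and increase to $s(\psi)$ as $t\searrow0$. Choose $e=e_t$ with $eDe\ne0$. The compact support of $\hat f_1$ bounds the spectrum of $B(b)$ under $\sigma$, uniformly in $b$. So $B(b)e_t=e_{t'}B(b)e_t$ for some $t'>0$ independent of $b$, and we take $e'=e_{t'}$.
\end{proof}

\begin{proposition}\label{T:exp}
If $\Phi$ is not mixing, then there are $J$ and $P$ as in Theorem \ref{T:main}.
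\end{proposition}

\begin{proof}
Take $B,e,e'$ from Lemma \ref{T:mult}, scaled so that $\|B(b)\|\le1$. Put $\B=\A\vt B(\ell^2)$, so that $\widetilde\B=\widetilde\A\vt B(\ell^2)$. By Proposition \ref{T:inv}(1), the formula
$$\Psi(x^*y)=m_b\,B(b)^*\ip{\xi_x(b)}{\xi_y(b)}B(b)$$
defines a normal completely positive map $\Psi:\M\to L^r(\A)$. Lemma \ref{T:dilation} gives $\Psi(x)=\Xi^*\pi(x)\Xi$ with $\pi:\M\to\B$. The same lemma lets us regard the $\zeta_x$ as columns with $\zeta_x^*\zeta_y=\Phi(x,y)$, since only $\Phi$ will matter.

For $a\in G$, take the weak mean
$$\eta_a=m_b\,\zeta_{ab}B(b)e\in L^2(\widetilde\B,\Tr).$$
Lemma \ref{T:mult} says that $(\zeta_{x_0}e)^*\eta_1\ne0$, so $c=\|\eta_1\|_2^2$ is positive. We have
$$\|\eta_a\|_2^2=m_b\,m_{b'}\Tr\big(eB(b)^*\Phi(ab,ab')B(b')e\big),$$
and therefore, by \eqref{E:harm},
\begin{equation}\label{E:mass}
\E\|\eta_{w_n}\|_2^2=c\qquad\text{for all }n.
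\end{equation}

For $a_i\in G$ and $y_i\in\widetilde\B$, Jensen's inequality gives
$$\Big\|\sum\eta_{a_i}y_i\Big\|_2^2\le m_b\Big\|\sum\zeta_{a_ib}B(b)ey_i\Big\|_2^2=\Big\|\sum\pi(a_i)\Xi ey_i\Big\|_2^2.$$
Thus $\sum\pi(a_i)\Xi ey_i\mapsto\sum\eta_{a_i}y_i$ is a contractive right module map. Extended by zero, it is left multiplication by a contraction $V\in\widetilde\B$. We have $V=V\pi(1)$ and
$$V\pi(a)\Xi e=\eta_a,\qquad a\in G.$$

Next we show that the mass in \eqref{E:mass} does not escape. Consider the bounded positive functionals on $\widetilde\B$ given by
$$\omega_n(y)=\E\Tr(\eta_{w_n}^*y\,\eta_{w_n}),\qquad\Theta(y)=m_b\Tr(e'\zeta_b^*y\,\zeta_be').$$
For $y\ge0$, Jensen's inequality and $B(b)e=e'B(b)e$ give
$$\|y^{1/2}\eta_a\|_2^2\le m_b\|y^{1/2}\zeta_{ab}e'\|_2^2.$$
Averaging over $a=w_n$ and using \eqref{E:stat}, we get $\omega_n\le\Theta$. Each $\omega_n$ is normal, so it is dominated by the normal part $\Theta_0$ of $\Theta$. Choose a projection $e_0\in\widetilde\B$ of finite trace with $\Theta_0(1-e_0)\le c/2$. Then $\omega_n(e_0)\ge c/2$ for all $n$. In terms of the positive contraction $d=V^*e_0V$, which has finite trace, this reads
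\begin{equation}\label{E:lower}
\Tr\big((\Xi e)^*\,\E[\pi(w_n)^*d\,\pi(w_n)]\,\Xi e\big)\ge c/2.
\end{equation}

By the mean ergodic theorem, the Ces\`aro means of $\E[\pi(w_n)^*d\,\pi(w_n)]$ converge in $L^2(\widetilde\B,\Tr)$. They are positive contractions, so they also converge $\sigma$-weakly. The limit $d_\infty$ is supported under $\pi(1)$, has finite trace by Fatou's lemma, and is nonzero by \eqref{E:lower}. It satisfies $d_\infty=\sum\mu(g)\pi(g)^*d_\infty\pi(g)$. By strict convexity it commutes with $\pi(G)$, hence with $\pi(\M)$.

So $\omega=\Tr(d_\infty\,\cdot)$ restricts to a nonzero positive normal functional on $\B$ with $\pi(\M)$ in its centralizer. Cut $\pi$ and $\omega$ down to a summand of
$$\B\cong(\N\vt B(\ell^2))\oplus(\N\vt B(\ell^2))^{\mathrm{op}}$$
on which $\omega$ is nonzero, and normalize. Then $\omega\circ\pi=\tau$. The equation $\tau(P_0(y)x)=\omega(y\pi(x))$, $x\in\M$, defines a normal positive $\M$-bimodule map $P_0$ from that summand to $\M$, with $P_0\circ\pi=\id$. Take $J=\pi$ and $P=\pi\circ P_0$. In the second summand, $J$ is an antiisomorphism into $\N\vt B(\ell^2)$.
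\end{proof}

\section{The mixing case}\label{S:mixing}

So far we have not used the lower estimate in Lemma \ref{T:rho}, which is where $q>2$ enters.

\begin{proposition}\label{T:notmixing}
The kernel $\Phi$ is not mixing.
\end{proposition}

\begin{proof}
Suppose that it is. Let $e\in\M$ be a nonzero projection with $v=2e-1\in G$, and put $t=\tau(e)$. Then
$$\theta(b)=\tfrac12(\zeta_b+\zeta_{vb})\in\Li(eb),\qquad\theta(b)\approx\xi_e(b).$$
By Proposition \ref{T:inv}(2), the function $D(b)=\ip{\theta(b)}{\theta(b)}-t\,h(1)$ has weak mean zero. By mixing, $\ip{\theta(b')}{\theta(b)}\approx0$ for each fixed $b'$.

Consider the iterated mean $\mathbf m=m_{b_1}m_{b_2}\cdots m_{b_L}$ on $G^L$, with $b_L$ innermost. Applying (F3) one variable at a time, we find $\mathbf m\|\sum_lD(b_l)\|_r^s\le C'L$, where $s>1$ and $C'$ is independent of $L$. Also $\mathbf m\|\ip{\theta(b_l)}{\theta(b_{l'})}\|_r=0$ for $l\ne l'$. So for large $L$ there are $b_1,\dots,b_L\in G$ with
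$$\Big\|\frac1L\sum_lD(b_l)\Big\|_r+\sum_{l\ne l'}\|\ip{\theta(b_l)}{\theta(b_{l'})}\|_r\le t.$$

For any choice of signs, $F=L^{-1/2}\sum\varepsilon_l\theta(b_l)$ belongs to $\Li(x)$, where $x=L^{-1/2}\sum\varepsilon_l\,eb_l$. Hence
$$\rho(x)^2\le\|\ip FF\|_r\le t\,(\|h(1)\|_r+1).$$
The average of $\|x\|_2^2$ over the signs is $t$, so we may choose them with $\|x\|_2^2\ge t$. Since $x=ex$, the right support of $x$ has trace at most $t$. Lemma \ref{T:rho}(2) now gives
$$1\le C_0^2\,t^{1-2/q}(\|h(1)\|_r+1).$$
This fails for small $t$.
\end{proof}

Propositions \ref{T:exp} and \ref{T:notmixing} together prove Theorem \ref{T:tech}.

\begin{proof}[Proof of Theorem \ref{T:main}]
The dual of $Y/Z$ is $Z^\perp/Y^\perp$. Passing to conjugate exponents if necessary, we may therefore assume $q>2$. If $p\le2$, every subquotient of $L^p(\N)$ is the dual of a space of type 2 and so has cotype 2. But $L^q(\M)$ contains $\ell^q$. Hence $p>2$, and Theorem \ref{T:tech} applies to the quotient map.

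For the last assertion, apply this with $\N\vt B(\ell^2)$ in place of $\N$. By Section 6 of [S], a *-(anti)isomorphism $J$ and a normal conditional expectation $P$ onto its range define an isometry through \eqref{E:typical}, with $w=J(1)$. The converse is trivial.
\end{proof}

\textit{Remark.} If $\N$ is injective, the conclusion of Theorem \ref{T:main} makes $\M$ injective. So for $q\ne2$, the $L^q$ space of a free group factor is not a subquotient of the $L^p$ space of any injective algebra ($1<p,q<\infty$). If $\N$ is a $\text{II}_1$ factor, the density of $\tau\circ J^{-1}\circ P$ commutes with $J(\M)$. Cutting by a finite spectral projection embeds $\M$ or $\M^{\mathrm{op}}$ in an amplification of $\N$.

\section{Tensor extensions and QWEP}\label{S:tensor}

We use the permanence properties of QWEP from [Ki] and [O]. The class contains the injective algebras. It is closed under opposites, tensoring with $B(\ell^2)$, passage to the range of a conditional expectation, weak closures of increasing unions, direct sums, and direct integrals.

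\begin{proof}[Proof of Theorem \ref{T:qwep}]
The implication (1) $\Rightarrow$ (2) is in [J]. Since $\ell^p$ is the completely complemented diagonal of $S^p$, (2) implies (3). Clearly (1) implies (4). If (4) holds, then (3) holds for $\N$, and it passes to subquotients of the coefficient space. It remains to prove (3) $\Rightarrow$ (1).

Assume (3). There is a constant $C$ such that $X=L^p(\M)$ satisfies
\begin{equation}\label{E:F}
\|T\otimes\id:\ell^p_n(X)\to\ell^p_n(X)\|\le C\|T\|_{cb}\qquad\text{for all }n\text{ and }T\in M_n.
\end{equation}
Otherwise a direct sum of matrices would violate (3). Inequality \eqref{E:F} passes to subspaces, hence to corners of $\M$ and to ranges of normal conditional expectations. We treat three cases.

\textit{(a) $\M$ is a $\text{II}_1$ factor with separable predual.} By Theorem \ref{T:hernandez} with $E=S^p$, the space $L^p(\M)$ is isomorphic to a subquotient of an ultraproduct of spaces $L^p(\N_i)$, where $\N_i=L^\infty(\nu_i)\vt B(\ell^2)$. By [R], this ultraproduct is $L^p(\N)$, where $\N$ is the dual of the ultraproduct of the $(\N_i)_*$. The algebra $\N$ is a summand of $(\prod\N_i)^{**}$, so it is QWEP. By Theorem \ref{T:main}, $\M$ is QWEP too.

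\textit{(b) $\M$ is finite.} It is the weak closure of an increasing union of subalgebras with separable predual, each the range of a normal conditional expectation. So we may assume that $\M_*$ is separable and disintegrate $\M$ into factors. Apply \eqref{E:F} to matrices over $\mathbb Q[i]$ and to tuples $(zx_j)$, where the $x_j$ come from a countable dense *-subalgebra over $\mathbb Q[i]$ and $z$ is any central projection. Since $p$th powers of norms are integrals over the center, almost every fiber satisfies \eqref{E:F}. Each such fiber is a matrix algebra or is covered by (a). So $\M$ is QWEP.

\textit{(c) $\M$ is properly infinite.} Passing to corners, we may assume that it has a faithful normal state $\varphi$. Let $\Gamma\subset\mathbb R$ be the discrete group of dyadic rationals and $\mathcal P=\M\rtimes_{\sigma^\varphi}\Gamma$, with implementing unitaries $u_g$. By Haagerup's reduction theorem ([HJX], Theorem 2.1), $\M$ is the range of a normal conditional expectation on $\mathcal P$. Moreover, $\mathcal P$ is the weak closure of an increasing union of finite subalgebras, each also the range of a normal conditional expectation. By (b), it suffices to verify \eqref{E:F} for $L^p(\mathcal P)$.

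For a finite set $F\subset\Gamma$, compress the regular representation to obtain a map $\mathcal P\to\M\otimes B(\ell^2(F))$. Map back by $x\otimes e_{g,h}\mapsto|F|^{-1}u_gxu_h^*$. Both maps are normal, unital and completely positive. They preserve the dual state on $\mathcal P$ and the product of $\varphi$ with the normalized trace. So they induce contractions between the $L^p$ spaces ([HJX], Theorem 5.1). Their composition multiplies $xu_g$ by $|F\cap(F+g)|/|F|$, and so tends pointwise to the identity of $L^p(\mathcal P)$ along a F\o lner sequence. Since $\M\otimes B(\ell^2(F))\cong\M$, inequality \eqref{E:F} passes to $L^p(\mathcal P)$ with the same constant.

Every von Neumann algebra is the direct sum of a finite and a properly infinite one, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{T:cor}]
Part (1) follows from Theorem \ref{T:qwep} and [JNVWY].

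For (2) we use a theorem of Goldbring and Hart [GH]: any computably enumerable set of conditions in the language of tracial von Neumann algebras which holds in $\mathcal R$ also holds in some separable $\text{II}_1$ factor that does not embed in an ultrapower of $\mathcal R$. Suppose that an algorithm as in (2) exists, with output $\gamma(T)$. Consider the conditions
$$\sup_{\|x_j\|_\infty\le1}\Big(\sum_i\tau\Big(\Big|\sum_jT_{ij}x_j\Big|^p\Big)-\gamma(T)^p\sum_j\tau(|x_j|^p)\Big)\le0.$$
The function $t^{p/2}$ is effectively approximated by rational polynomials on bounded intervals, so these amount to a computably enumerable set of conditions. They hold in $\mathcal R$, by (1) $\Rightarrow$ (2) of Theorem \ref{T:qwep}. By homogeneity and density, any separable $\text{II}_1$ factor satisfying them satisfies \eqref{E:F}. It is then QWEP by case (a) above, and so embeds in an ultrapower of $\mathcal R$. This is a contradiction.
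\end{proof}

\section{Conclusion}

For $\text{II}_1$ factors and stable targets, Theorem \ref{T:main} shows that the weakest of the usual linear relations between $L^p$ spaces already implies the strongest: an isomorphic subquotient yields a typical isometry. Theorem \ref{T:qwep} shows that Junge's hypothesis is exactly the right one. The restrictions on the exponents in these results are real. Every separable Banach space is a quotient of $\ell^1$, and $L^2(\M)$ is a Hilbert space.

Two things are left open. First, the trace on $\M$ was essential in Theorem \ref{T:main}, because the same unitaries served both as elements of $L^q(\M)$ and as steps of the walk. We do not know whether the theorem holds, with $q=p$, for a domain of type III. (Theorem \ref{T:qwep} has no such restriction.) Second, the map in Corollary \ref{T:cor}(1) comes from a separation argument. It would be interesting to know whether it can be taken to be a Fourier multiplier on the circle, or a Schur multiplier on $S^p$.

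\end{document}
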